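\documentclass[10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\sH}{{\sf H}}
\newcommand{\sN}{{\sf N}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
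\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\mathbf x}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\dS}{dS}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Split Haag--Kastler nets without modular covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Morinelli and Neeb found covariant, non-local nets on wedges which are not modular covariant. We construct a local, additive, Poincar\'e covariant net of von Neumann algebras on four-dimensional Minkowski space which satisfies Haag duality, energy nuclearity and the split property, and is not modular covariant. In particular, modular covariance cannot be derived from the split property, as Guido and Longo had proposed. We also obtain local examples on de Sitter spacetime and in other dimensions.
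\end{abstract}
\tableofcontents

\section{Introduction}

Tomita--Takesaki theory attaches a one-parameter group of unitaries to every von Neumann algebra with a cyclic and separating vector. In Algebraic Quantum Field Theory (AQFT) it applies to the vacuum and the algebra of a wedge region. For nets generated by finite-component Wightman fields, the resulting group represents the Lorentz boosts of the wedge \cite{BW76}. This is the Bisognano--Wichmann (BW) property. Modular covariance asks only that the modular group move the algebras of the net as the boosts do. It does not refer to a chosen representation of the Poincar\'e group, and it suffices for the PCT and Spin--Statistics Theorems \cite{BGL95, GL95}.

Part of this geometric behaviour follows from positivity of the energy alone \cite{Bo92}. The full BW property has been derived for conformal nets \cite{BGL93}, for classes of asymptotically complete theories \cite{Mu01, DM20}, and under conditions on the representation or on the symmetry group \cite{Mo18, MNO26}. It fails when a free field is tensored with a unitary representation of the Lorentz group \cite{St67, LMR16, Mo18}, but those nets remain modular covariant. They are excluded by the split property, which makes the Poincar\'e representation unique \cite[Thm.~3.1]{BGL93}. Guido and Longo noted that no Poincar\'e covariant counterexample to modular covariance was known, and proposed the split property as the hypothesis from which to derive it \cite[Introduction]{GL95}.

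Two kinds of nets without modular covariance are close to our work. Yngvason's examples \cite{Yn94} are local, but Lorentz covariance is given up. Morinelli and Neeb \cite[Thm.~3.5, \S 3.2.3]{MN22} obtained covariant examples on two-dimensional de Sitter space and on three-dimensional Minkowski space (see also the survey \cite{Mo25}). Their nets are defined on wedges and are not local. A twisted-local variant is given in \cite[\S 4]{MN22}.

In this paper we construct a Poincar\'e covariant net on $\R^{1+3}$, with positive energy, a unique vacuum and a mass gap, which is not modular covariant although it satisfies locality, additivity, the Reeh--Schlieder property for all open sets, Haag duality, the time slice property, energy nuclearity and the split property (Theorem~\ref{thm:main}). This answers the proposal of Guido and Longo in the negative. By restriction we get local split counterexamples on both spacetimes of \cite{MN22}.

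We start from a massive free field tensored with a unitary Lorentz representation. That net has too many local vectors of low energy and high spin to be nuclear. Its local wave functions are holomorphic on the complex mass shell, and we modify them along a divisor. We impose vanishing conditions on a sparse set of coefficients of their expansion and admit the dual poles, so that Haag duality survives. The conditions depend on a sequence of integers. When these are large, vectors of low energy almost satisfy a stronger system of conditions, which leaves only polynomially many of them.

Several ingredients have precedents. The modification resembles a Hecke modification of a vector bundle. The $\mathfrak{sl}_2$-calculus along a hypersurface and the associated boundary operators come from conformal geometry \cite{Ju09, GW14}. Differential operators of high order were used to thin out a net in \cite{Lu97}, and the effect of high helicity on phase space appears in \cite{LMPR19}. We prove what we need of these ideas directly.

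Section~\ref{sec:2} introduces the axioms, the representation and the test functions. Subsection~\ref{sub:family} constructs a family of Haag dual nets, Subsection~\ref{sub:phase} estimates their phase space, and Subsection~\ref{sub:main} proves the main theorem. Section~\ref{sec:4} treats higher dimensions and states what remains open.

\section{Preliminaries}\label{sec:2}

We first recall second quantization and the properties of nets. Subsections~\ref{sub:rep} and \ref{sub:gevrey} set up the data for the construction. Scalar products are antilinear in the first argument, and $c,C$ denote positive constants which may change from line to line.

\subsection{One-particle subspaces and second quantization}

Let $\sH$ be a closed real subspace of a complex Hilbert space $\cH$. We write $P_\sH$ for the real orthogonal projection onto it and $\sH'$ for its complement with respect to $\Im\la\cdot,\cdot\ra$. It is \emph{cyclic} if $\sH+i\sH$ is dense, and \emph{standard} if $\sH$ and $\sH'$ are cyclic. A standard subspace has a modular operator $\Delta_\sH$, with $\sH\subset\operatorname{dom}\Delta_\sH^{1/2}$ and $\Delta_{\sH'}=\Delta_\sH^{-1}$. A closed cyclic subspace of $\sH$ which is invariant under the modular group equals $\sH$ (see \cite{Lo08}).

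On the symmetric Fock space, with vacuum $\Omega$ and exponential vectors $e^v$, the Weyl operators act by
\[ {\rm W}(h)e^v=e^{-\|h\|^2/2-\la h,v\ra}e^{v+h}. \]
The map $\sH\mapsto\cR(\sH):=\{{\rm W}(h):h\in\sH\}''$ is injective, preserves joins and intersections, and satisfies $\cR(\sH')=\cR(\sH)'$ \cite{Ar63}. The vacuum is cyclic for $\cR(\sH)$ if $\sH$ is cyclic. For standard $\sH$, the modular group of $\cR(\sH)$ is the second quantization $\Gamma(\Delta_\sH^{it})$.

The next lemma is a version, for arbitrary real subspaces, of the estimate of Buchholz and Wichmann \cite{BuW86}. We write $\|\cdot\|_1$ for the nuclear norm.

\begin{lemma}\label{lem:fock}
Let $0\le X\le\theta<1$ be an operator on $\cH$ such that $XP_\sH$ is of trace class. Then the map $A\mapsto\Gamma(X)A\Omega$ on $\cR(\sH)$ has nuclear norm at most $\exp\big(4(1-\theta)^{-3/2}\|XP_\sH\|_1\big)$.
\end{lemma}

\begin{proof}
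For $\eta\in\cH$ put $a=P_\sH\eta$, $b=P_\sH(i\eta)$, $u=(a-ib)/2$ and $v=-(a+ib)/2$. Then $\la u,h\ra-\la h,v\ra=\la\eta,h\ra$ for $h\in\sH$. Hence $\la e^\eta,A\Omega\ra=e^{-\la u,v\ra}\la e^u,Ae^v\ra$ holds for $A={\rm W}(h)$, and so for all $A\in\cR(\sH)$. As $u-v=a$, replacing $\eta$ by $X\eta$ gives
\begin{equation}\label{eq:barg}
|\la e^\eta,\Gamma(X)A\Omega\ra|\le\|A\|\exp\big(\tfrac12\|P_\sH X\eta\|^2\big).
\end{equation}
The operator $X(P_\sH+P_{i\sH})X$ is complex linear. It has an orthonormal eigenbasis with eigenvalues $b_j^2$, where $\sum b_j\le\|XP_\sH\|_1$. Put $t_j^2=\min(\theta,b_j^2/(1-\theta))$. Splitting the coordinates of $\eta$ according to which value is the minimum, we get $\|P_\sH X\eta\|^2\le\sum t_j^2|\eta_j|^2$ from the Cauchy--Schwarz inequality.

By \eqref{eq:barg} and Cauchy's estimates, the coefficient of $\Gamma(X)A\Omega$ at the occupation number vector $(\nu_j)$ has modulus at most
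\[ \|A\|\prod_j\sqrt{\nu_j!}\,(et_j^2/\nu_j)^{\nu_j/2}\le\|A\|\prod_j(\nu_j+1)t_j^{\nu_j}. \]
Summing over $(\nu_j)$ bounds the nuclear norm by $\prod(1-t_j)^{-2}\le\exp\big(2\sum t_j/(1-\sqrt\theta)\big)$, which implies the claim.
\end{proof}

\subsection{Nets and their properties}

A \emph{double cone} is a Poincar\'e transform of a compact set $K_r=\{|x_0|+|\bx|\le r\}$, $r>0$. Its \emph{base} is the image of $K_r\cap\{x_0=0\}$. A \emph{wedge} $W$ is a transform of $W_1=\{|x_0|<x_1\}$, and $\lambda_W$ is its group of boosts. A prime on a region denotes the interior of its spacelike complement.

\begin{definition}
A \emph{one-particle net} consists of a positive energy representation $(U,\cH)$ of $\cP_+^\uparrow$ and an isotone map $\cO\mapsto\sH(\cO)$ from open sets to closed real subspaces with $U(g)\sH(\cO)=\sH(g\cO)$. For a double cone $K$ we put $\sH(K):=\bigcap_{\cO\supset K}\sH(\cO)$. We consider the following properties.
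\begin{itemize}
\item[(L)] {\bf Locality:} $\sH(\cO_1)\subset\sH(\cO_2)'$ if $\cO_1\subset\cO_2'$.
\item[(A)] {\bf Additivity:} $\sH(\bigcup_i\cO_i)$ is the closed span of the $\sH(\cO_i)$.
\item[(RS)] {\bf Reeh--Schlieder property:} $\sH(\cO)$ is cyclic if $\cO\ne\emptyset$.
\item[(HD)] {\bf Haag duality:} $\sH(K)=\sH(K')'$ for all double cones $K$.
\item[(TS)] {\bf Time slice property:} $\sH(K)\subset\sH(\cO)$ if $\cO$ contains the base of $K$.
\item[(MC)] {\bf Modular covariance:} $\Delta_{\sH(W_a)}^{-it}\sH(W_b)=\sH(\lambda_{W_a}(2\pi t)W_b)$ for all wedges $W_a,W_b$ and $t\in\R$.
\end{itemize}
Each is equivalent to the corresponding property of the net $\cA(\cO):=\cR(\sH(\cO))$. For this net, with Hamiltonian $H$, we also consider:
\begin{itemize}
\item[(N)] {\bf Energy nuclearity:} for bounded $\cO$ there are $\beta_0,\gamma>0$ such that $\cA(\cO)\ni A\mapsto e^{-\beta H}A\Omega$ has nuclear norm at most $e^{(\beta_0/\beta)^\gamma}$ for all $\beta>0$.
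\item[(S)] {\bf Split property:} for bounded $\cO_1,\cO_2$ with $\overline{\cO_1}\subset\cO_2$, some type I factor lies between $\cA(\cO_1)$ and $\cA(\cO_2)$.
\end{itemize}
\end{definition}

For a net with a unique vacuum, (L), (RS) and (N) imply (S) \cite{BDF87}. Condition (MC) is the one of \cite{MN22}. The condition in \cite{GL95} allows arbitrary regions in place of $W_b$, so it fails whenever (MC) does.

\subsection{A representation containing all integer spins}\label{sub:rep}

Let $Q=\{p\in\C^4:p^2=1\}$ be the complex mass shell. The map $p\mapsto\tilde p=p_0-\bp\cdot\boldsymbol\sigma$, with the Pauli matrices $\boldsymbol\sigma$, identifies $Q$ with $\SL_2(\C)$. The real points form a two-sheeted hyperboloid $\Sigma$, on which we put $\omega=|p_0|$ and $\eps=\operatorname{sgn}p_0$ and use the measure $d\bp/\omega$. Set
\[ \rho(p,z)=z^*\tilde pz,\qquad z\in\C^2. \]
The covering $\Lambda$ of the Lorentz group is defined by $\rho(\Lambda(g)p,gz)=\rho(p,z)$. On $\Sigma\times\bS^3$ the function $\rho$ is real and $(2\omega)^{-1}\le|\rho|\le2\omega$.

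Let $V$ be the space of even functions in $L^2(\bS^3)$, for the normalized measure. We extend them to $\C^2\setminus\{0\}$ as positively homogeneous functions of degree $\delta=-2+2i$. Then $(\pi(g)v)(z)=v(g^{-1}z)$ is a unitary representation of the Lorentz group. On $\cK:=L^2(\Sigma,V\otimes\C^2)$ we define
\[ (U(x,g)\xi)(p)=e^{ipx}\pi(g)\xi(\Lambda(g)^{-1}p),\qquad[\xi,\eta]:=\la\xi,\eps\eta\ra_\cK. \]
The one-particle space $\cH$ is $\cK$ with the complex structure $i\eps$. There $U$ has positive energy, mass $1$ and Hamiltonian $\omega$, and $\Im\la\xi,\eta\ra_\cH=\Im[\xi,\eta]$. We compute in $\cK$. Our local subspaces will be complex subspaces of $\cK$, so their symplectic complements in $\cH$ are their complements for $[\cdot,\cdot]$.

Let $Y(p)=\sum_{a,b}(\operatorname{adj}\tilde p)_{ab}\,\partial_{z_a}\partial_{\bar z_b}$, where adj is the adjugate. This constant coefficient operator on $\C^2$ is linear in $p$ and covariant under $\SL_2(\C)$. For $p\in Q$ and $v$ homogeneous of degree $\delta'$,
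\begin{equation}\label{eq:sl2}
Y(\rho^av)=\rho^aYv+a(a+\delta'+1)\rho^{a-1}v.
\end{equation}
On functions of degree $\delta$ we define
\[ T(p):=w_0-\rho Y(p),\qquad\text{where}\quad w_a:=(a+\tfrac12-i)^2,\quad a\in\Z. \]
The $w_a$ are distinct, $|\Im w_a|\ge1$, and $\overline{w_a}=w_{-1-a}$. From \eqref{eq:sl2} we get
\begin{equation}\label{eq:T}
T\rho^a=\rho^a(w_a-\rho Y),\qquad\prod_{0\le a<j}(w_a-T)=\rho^jY^j.
\end{equation}
In the first formula $Y$ acts on functions of degree $\delta-2a$. We identify homogeneous functions with their restrictions to $\bS^3$. In each degree, $Y$ then becomes a second order operator on $\bS^3$ with real analytic coefficients.

Let $P_s$, $s=0,1,\dots$, be the projection of $V$ onto the spherical harmonics of degree $2s$, and put $S=\sum(s+1)P_s$. For $\tilde p=\pm1$ we have $\rho Y=\frac14|z|^2\Delta_{\R^4}$, so $T(p)=\sum(s+\frac12)^2P_s$. By covariance,
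\[ T(p)=\sum_s(s+\tfrac12)^2E_s(p),\qquad E_s(p)=\pi(g)P_s\pi(g)^{-1}\quad\text{for }p=\pm\Lambda(g)(1,\mathbf 0). \]
Thus $E_s$ projects $\cK$ onto spin $s$. The operator $T$ is selfadjoint on $\cK$, commutes with $U$, and $T-\frac14$ is the Pauli--Lubanski Casimir operator.

Since $T(p)$ is quadratic in $p$ and rotation covariant, $P_{s'}T(p)P_s=0$ for $|s-s'|>2$. Since it has order two, $\|T(p)S^{-2}\|\le C\omega^2$. For $p\in\Sigma$ and $n\ge1$ it follows that
\begin{equation}\label{eq:band}
\|T(p)^nP_{\le a}\|+\|S^{2n}E_{\le a}(p)\|\le(C\omega(a+n))^{2n};
\end{equation}
the bound for the second term follows from that for the first by conjugating with $\pi(g)$. Taking $n$ to be a small multiple of $b/\omega$ gives
\begin{equation}\label{eq:off}
\|E_{\ge b}(p)P_{\le a}\|+\|P_{\ge b}E_{\le a}(p)\|\le Ce^{-cb/\omega}\qquad\text{for }b\ge C\omega a.
\end{equation}

\subsection{Gevrey vectors}\label{sub:gevrey}

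We need test functions to which entire functions of $T$ can be applied. Let $\cS$ consist of the $\xi\in\cK$ with
\[ \|\omega^aS^b\xi\|\le C_\xi^{a+b+1}a!^2b!^6\qquad(a,b\ge0). \]
Let $\cD(\cO)\subset\cS$ consist of the restrictions to $\Sigma$ of the transforms $\hat f(p)=\int e^{ipx}f(x)\,dx$, where $f\in C_c^\infty(\cO,V\otimes\C^2)$ and $\|\partial^\alpha S^bf\|_{L^2}\le C_f^{|\alpha|+b+1}|\alpha|!^2b!^6$. So $f$ is of Gevrey order $2$ in $x$ and $6$ in $z$. These spaces are covariant, and they are additive because Gevrey partitions of unity exist. By locality of the free field, $[\cD(\cO),\cD(\cO')]=0$. For a double cone put $\cD(K)=\bigcap_{\cO\supset K}\cD(\cO)$.

We call an entire function $F$ \emph{admissible} if its order is at most $1/20$, and write $F^*(w)=\overline{F(\bar w)}$. A \emph{mollifier} is a compactly supported probability density on $\cP_+^\uparrow$ of Gevrey order $2$.

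\begin{lemma}\label{lem:gev}
{\rm(a)} Differential operators on $\bS^3/\{\pm1\}$ with real analytic coefficients depending polynomially on $p$ preserve $\cS$ and $\cD(\cO)$. The space $\cS$ is also preserved by $\rho^{-1}$ and by $F(T)$ for admissible $F$. For $a\in\Z$,
\begin{equation}\label{eq:filt}
(F(T)-F(w_a))\,\rho^a\cD(\cO)\subset\rho^{a+1}\cD(\cO)\subset\rho^a\cD(\cO).
\end{equation}
{\rm(b)} For a mollifier $h$, the operator $U(h)$ maps the unit ball of $\cK$ into $\cS$, with a uniform constant $C_\xi$.

\noindent{\rm(c)} If $\xi\in\cS$ and $[\cD(K'),\xi]=0$, then $\xi\in\cD(\cO)$ for every $\cO$ containing the base of $K$.

\noindent{\rm(d)} Each $\xi\in\cD(K_r)$ has the form $\xi_0(\bp)+p_0\xi_1(\bp)$, where $\xi_0,\xi_1$ are Fourier transforms of smooth functions supported in $|\bx|\le r$. In particular $\xi$ extends to an entire function. If it vanishes on
\[ \cZ:=\{(p,z)\in Q\times\bS^3:\rho(p,z)=0\}, \]
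then $\xi\in\rho\cD(K_r)$.
\end{lemma}

\begin{proof}
(a) In the definitions we may replace $S^b$ by words of length at most $b$ in the rotation vector fields of $\bS^3$. The first claim is then the Leibniz rule. A word of length $b$ applied to $\rho^{-1}$ is bounded by $C^{b+1}b!\,\omega^{2b+1}$. As $b!\,(2b+1)!^2\le C^{b+1}b!^6$, the Leibniz rule also shows that $\rho^{-1}\cS\subset\cS$.

If $A$ is an operator as in the first claim, of order and degree at most $2$, the same rule gives
\[ \|\omega^aS^bA^n\xi\|\le C^{a+b+n+1}(a+2n)!^2(b+2n)!^6\le C_1^{a+b+n+1}a!^2b!^6n!^{16}, \]
and likewise for test functions. The Taylor coefficients of $F$ are $O(n!^{-17})$, so the series $F(A)$ preserves $\cS$ and $\cD(\cO)$. Applying this to $A=w_a-\rho Y$ and using \eqref{eq:T}, we see that $F(T)$ preserves every $\rho^a\cD(\cO)$. Now \eqref{eq:filt} follows by factoring $w-w_a$ out of $F(w)-F(w_a)$.

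(b) A product of $n$ generators of $U$, applied to $U(h)$, has norm at most $C^{n+1}n!^2$. This bounds $\omega^aU(h)$. By \eqref{eq:band}, $\|S^{2n}\xi\|\le C^{n+1}\|\omega^{2n}(T+n^2)^nT\xi\|$. As $T$ has degree $4$ in the generators, $\|S^{2n}U(h)\|\le C^{n+1}(2n)!^6$. The mixed bounds follow by the Cauchy--Schwarz inequality.

(c) The space $\cS$ is $U$-invariant, because $\pi(g)$ is given by an analytic diffeomorphism and an analytic multiplier. So let $K=K_r$. The Klein--Gordon solution $\check\xi(x)=\int_\Sigma\eps e^{-ipx}\xi(p)$ vanishes on $K_r'$. Let $\vartheta(x_0)$ be a step function of Gevrey order $2$ with derivative supported close to $0$. Then $f=(\Box+1)(\vartheta\check\xi)$ is supported in $\cO$, and $\hat f|_\Sigma$ is a fixed non-zero multiple of $\xi$.

(d) Up to constants, $\xi_1$ and $\xi_0$ are the Fourier transforms of the Cauchy data of $\check\xi$. Suppose that $\xi$ vanishes on $\cZ$, and fix $z$. Then $\rho=p_0-\mathbf e\cdot\bp$ with a unit vector $\mathbf e$, and $d\rho\neq0$ on $Q\cap\{\rho=0\}$. So $\xi/\rho$ is holomorphic on $Q$, and hence equals $\eta_0(\bp)+p_0\eta_1(\bp)$ with entire $\eta_i$. The products of the $\eta_i$ with the polynomial $1+\bp^2-(\mathbf e\cdot\bp)^2$ are the two components of $(p_0+\mathbf e\cdot\bp)\xi$. An entire quotient of the Fourier transform of a distribution supported in a ball by a polynomial is again such a transform \cite[Thm.~7.3.2]{Ho90}. Hence $\rho^{-1}\xi\in\cS$ has Cauchy data in $|\bx|\le r$, and (c) applies.
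\end{proof}

\section{Haag--Kastler nets which are not modular covariant}\label{sec:3}

We construct a Haag dual net $\sH_\bn$ for every sequence $\bn=(n_l)_{l\ge1}$ of positive integers. We then show that, for a sequence growing fast enough, the net is nuclear and not modular covariant.

\subsection{A family of Haag dual nets}\label{sub:family}

For $z\in\bS^3$, write the matrix of $\tilde p$ in the orthonormal basis $z$, $z^c=(-\bar z_2,\bar z_1)$ as
\begin{equation}\label{eq:u}
\begin{pmatrix}\rho&u\\u^*&\rho'\end{pmatrix},\qquad\text{so that}\quad\rho\rho'-uu^*=1\quad\text{on }Q.
\end{equation}
The entries are linear in $p$, and $u^*=\bar u$ for real $p$. Conjugation with $U(g)$ multiplies $\rho$ by a positive analytic function of $z$. Since $\det(z,z^c)=1$, it changes $u$ and $u^*$ only by analytic multiples of $\rho$.

We fix scales and blocks of integers
\[ m_l:=2^{5^l},\qquad B_l:=\{a\in\Z:m_{l+3}\le a<m_{l+3}+3m_{l+1}\},\qquad B:=\bigcup_{l\ge1}B_l. \]
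Note that $m_{l+1}=m_l^5$. For $a\ge0$ we define selfadjoint matrix functions by
\[ \Pi_a:=1\quad(a\notin B),\qquad\Pi_a:=\frac12\begin{pmatrix}1&(u^*)^{2n_l}\\u^{2n_l}&1\end{pmatrix}\quad(a\in B_l),\qquad\Pi_{-1-a}:=1-\Pi_a. \]
By \eqref{eq:u}, $\Pi_a\Pi_{-1-a}$ is $\rho$ times a polynomial in $p,z,\bar z$.

Let $\cI_j$ be the set of admissible functions which vanish at $w_a$ for all $a>j$ with $\Pi_a\ne1$. The number of $a\in B$ with $|w_a|\le r$ is $O(r^{1/50})$. Hence
\[ F_n(w):=\prod_{a\in B,\ a>n}(1-w/w_a)\in\cI_n\qquad(n\ge0). \]
These functions have no real zeros and do not depend on $\bn$. On $[0,\infty)$ they are dominated by the admissible function $\prod_{a\in B}(1+w/|w_a|)$. So $F_n^*(T)\xi$ and $(F_nF_n^*)(T)\xi$ converge to $\xi$ for $\xi\in\cS$.

\begin{definition}
We define $\sH(\cO)=\sH_\bn(\cO)$ as the closure of
\[ \cM(\cO):=\operatorname{span}\{F(T)\rho^j\Pi_jf:\ j\in\Z,\ F\in\cI_j,\ f\in\cD(\cO)\}\subset\cS. \]
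\end{definition}

\begin{lemma}\label{lem:net}
$\sH$ is a one-particle net satisfying {\rm(L), (A)} and {\rm(RS)}. Moreover,
\begin{equation}\label{eq:next}
F(T)\rho^{j+1}\cD(\cO)\subset\cM(\cO)\qquad\text{for }F\in\cI_j.
\end{equation}
\end{lemma}

\begin{proof}
Let $k>j$ be minimal with $\Pi_k=1$. Then $F=G\prod_{j<a<k}(w-w_a)$ with $G\in\cI_k$, and \eqref{eq:filt} gives \eqref{eq:next}. The transformation rules for $\rho,u,u^*$ show that $U(g)\rho^j\Pi_j\cD(\cO)\subset\rho^j\Pi_j\cD(g\cO)+\rho^{j+1}\cD(g\cO)$. With \eqref{eq:next} this proves covariance. Isotony and additivity are inherited from $\cD$.

For locality it suffices to show that $\Pi_j\rho^j(F^*G)(T)\rho^k\Pi_k$ preserves $\cD(\cO)$, where $F\in\cI_j$, $G\in\cI_k$ and $\Pi_j,\Pi_k\ne0$. Put $b=-1-j$, so that $\Pi_b\ne1$. If $k>b$, the claim is immediate from \eqref{eq:filt}. If $k=b$, it follows from \eqref{eq:filt} and the divisibility of $\Pi_j\Pi_b$ by $\rho$. Let $k<b$. Then $F^*(w_a)=0$ if $a<b$ and $\Pi_a\ne0$, and $G(w_a)=0$ if $a>k$ and $\Pi_a\ne1$. So $F^*G$ vanishes at all of $w_k,\dots,w_b$. Therefore $(F^*G)(T)$ maps $\rho^k\cD(\cO)$ into $\rho^{b+1}\cD(\cO)=\rho^{-j}\cD(\cO)$, as required.

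By positivity of the energy and additivity, a vector $\xi$ orthogonal in $\cH$ to $\sH(\cO)$, $\cO\neq\emptyset$, is orthogonal to $\sH(\R^4)$. For every mollifier $h$, the vector $F_0^*(T)U(h)\xi$ is then orthogonal to the dense subspace $\cD(\R^4)$ of $\cK$. As $F_0$ has no real zeros, $U(h)\xi=0$, and so $\xi=0$.
\end{proof}

For $n\ge1$ with $n\notin B$, let $\ell_a$, $-n\le a<n$, be the Lagrange interpolation polynomials for the nodes $w_{-n},\dots,w_{n-1}$. For $\xi\in\cS$ we have the expansion
\begin{equation}\label{eq:exp}
F_n^*(T)\xi=\sum_{a=-n}^{n-1}\rho^af_a(\xi),\qquad f_a(\xi):=\rho^{-a}(\ell_aF_n^*)(T)\xi\in\cS.
\end{equation}

\begin{lemma}\label{lem:coef}
If $\xi\in\cS\cap\sH(K')'$ and $\cO$ contains the base of $K$, then
\[ f_a(\xi)\in\cD(\cO)\qquad\text{and}\qquad(1-\Pi_a)f_a(\xi)\in\rho\cD(\cO). \]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gev}(c), $\Pi_j\rho^jF^*(T)\xi\in\cD(\cO)$ for all $j$ and all $F\in\cI_j$. For $j=n$ and $F=F_n$ this says that $F_n^*(T)\xi\in\rho^{-n}\cD(\cO)$. As $\ell_a$ vanishes at $w_{-n},\dots,w_{a-1}$, the first claim follows from \eqref{eq:filt}. For the second, take $j=-1-a$ and $F=F_n\ell_j\in\cI_j$, and note that $\ell_j^*=\ell_a$ and $\Pi_j=1-\Pi_a$.
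\end{proof}

\begin{proposition}\label{prop:dual}
For every $\bn$, the net $\sH_\bn$ satisfies {\rm(HD)} and {\rm(TS)}.
\end{proposition}

\begin{proof}
Locality gives $\sH(K)\subset\sH(K')'$. It remains to show that $\sH(K')'\subset\sH(\cO)$ if $\cO$ contains the base of $K$. Take a slightly larger concentric double cone $\tilde K$ whose base lies in $\cO$. Mollifiers supported near the identity map $\sH(K')'$ into $\cS\cap\sH(\tilde K')'$, so it suffices to treat a vector $\xi$ in the latter space. Write
\[ (F_nF_n^*)(T)\xi=\sum_a(F_n\ell_a)(T)\rho^af_a(\xi)+F_n(T)\Big(1-\sum_a\ell_a^2\Big)(T)F_n^*(T)\xi. \]
Here $F_n\ell_a\in\cI_a$ and $f_a(\xi)\in\Pi_a\cD(\cO)+\rho\cD(\cO)$, so the first sum lies in $\cM(\cO)$ by \eqref{eq:next}. The polynomial $1-\sum\ell_a^2$ vanishes at all nodes, so the last term lies in $F_n(T)\rho^n\cD(\cO)\subset\cM(\cO)$. Letting $n\to\infty$ outside $B$, we get $\xi\in\sH(\cO)$.
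\end{proof}

\subsection{Phase space estimates}\label{sub:phase}

We first identify a space $\cL_l$, independent of $\bn$, which contains the limits of local vectors as $n_l,n_{l+1},\ldots\to\infty$. We then estimate the low energy part of $\cL_l$. For fixed $l$ we abbreviate
\[ m=m_l,\qquad N=m_{l+1}=m^5,\qquad j_0=m_{l+3},\qquad\Phi(w)=\prod_{a\in B_1\cup\dots\cup B_{l-1}}(w-w_{-1-a}). \]
Then $\deg\Phi\le6m$ and $\|\Phi(T)^{-1}\|\le1$. Let $\cL_l$ be the closure of the space of all $\xi\in\cS$ for which
\begin{equation}\label{eq:L}
\eta:=\Phi(T)\xi\in\cD(K_m)\qquad\text{and}\qquad Y^{j_0}\eta\in\rho^{3N}\cD(K_m).
\end{equation}
We cut off energy and spin with the projections
\[ R_l:=1_{[1,m_l]}(\omega)\,E_{\le m_{l+6}},\qquad R_l^+:=R_l\,E_{>m_{l+5}}. \]

\begin{lemma}\label{lem:limit}
Fix $l$ and let $\bn^{(\nu)}$ be sequences with $\min_{k\ge l}n^{(\nu)}_k\to\infty$. If $\xi_\nu\in\sH_{\bn^{(\nu)}}(K_{m/2})$ converge weakly to $\xi$, then $\xi\in\cL_l$ and $\|R_l(\xi_\nu-\xi)\|\to0$.
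\end{lemma}

\begin{proof}
Fix $n\notin B$ with $n\ge j_0+3N$, and a mollifier $h$ supported near the identity. Lemma~\ref{lem:coef} applies to $U(h)\xi_\nu$ and $K_m$. Put $f_{a,\nu}=f_a(U(h)\xi_\nu)$ and $f_a=f_a(U(h)\xi)$. By the estimates in Lemma~\ref{lem:gev}, $\omega^bS^bf_{a,\nu}\to\omega^bS^bf_a$ weakly for every $b$. So $f_a\in\cD(K_m)$ by part (c) of that lemma, and $f_{a,\nu}\to f_a$ pointwise on $Q\times\bS^3$ by part (d).

If $\Pi_a=0$, then all $f_{a,\nu}$, and hence $f_a$, vanish on $\cZ$. If $a$ or $-1-a$ belongs to $B_k$ with $k\ge l$, the two components of $f_{a,\nu}$ satisfy
\[ f^{(2)}_{a,\nu}=\pm u^{2n_k^{(\nu)}}f^{(1)}_{a,\nu}\qquad\text{on }\cZ. \]
So on $\cZ$ we have $f_a^{(2)}=0$ where $|u|<1$, and $f_a^{(1)}=0$ where $|u|>1$. For fixed $z$, the coordinates $(u,\rho')$ identify the fibre of $\cZ$ with the connected manifold $\C^\times\times\C$. Hence $f_a$ vanishes on $\cZ$ in this case too.

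In both cases $\rho^af_a\in\rho^{a+1}\cD(K_m)$ by Lemma~\ref{lem:gev}(d). For every $a$ we have $(T-w_a)\rho^af_a\in\rho^n\cD(K_m)$, because $(w-w_a)\ell_a$ vanishes at all nodes. By \eqref{eq:filt}, $T-w_a$ is injective on $\rho^{a+1}\cD(K_m)/\rho^n\cD(K_m)$. So in both cases $\rho^af_a\in\rho^n\cD(K_m)$.

Modulo $\rho^n\cD(K_m)$, formula \eqref{eq:exp} thus writes $F_n^*(T)U(h)\xi$ as a sum of eigenvectors $\rho^af_a$ of $T$, where either $a\ge0$ and $a\notin B_l$, or $-1-a\in B_1\cup\dots\cup B_{l-1}$. The operator $\Phi(T)$ removes the terms of the second kind. Applying $\rho^{j_0}Y^{j_0}=\prod_{0\le a<j_0}(w_a-T)$ then leaves only terms with $a\ge j_0+3N$. So $F_n^*(T)U(h)\xi$ satisfies \eqref{eq:L}. Letting $n\to\infty$ and shrinking the support of $h$, we obtain $\xi\in\cL_l$.

For the second claim let $\zeta\in F_0(T)\cD(K_1)$, a local vector for all our nets. The Klein--Gordon solution belonging to the scalar function $p\mapsto\la\zeta(p),\xi_\nu(p)\ra$ is $x\mapsto[U(x)\zeta,\xi_\nu]$. By locality its Cauchy data lie in a fixed ball. These scalar functions converge weakly in $L^2(\Sigma)$, and therefore uniformly on bounded sets.

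For any $p\in\Sigma$, the values $\zeta(p)$ include all eigenvectors of $T(p)$. The projections $E_s(p)$ have finite rank and are norm continuous in $p$. By compactness, for each $\tau>0$ there are finitely many $\zeta_i$ with
\[ \|E_{\le m_{l+6}}(p)v\|\le\tau\|v\|+\sum_i|\la\zeta_i(p),v\ra|\qquad(v\in V\otimes\C^2,\ \omega\le m). \]
Hence $\limsup\|R_l(\xi_\nu-\xi)\|\le\tau\sup\|\xi_\nu-\xi\|$ for every $\tau>0$.
\end{proof}

In the next two lemmas $l$ is large, and all constants are independent of $l$. We call a quantity \emph{negligible} if it is $O(e^{-cm^5})$. Each $m_{l+k}$ with fixed $k$ is a fixed power of $m$.

\begin{lemma}\label{lem:key}
Let $\xi$ and $\eta$ be as in \eqref{eq:L}, with $\|\xi\|\le1$. Then
\begin{equation}\label{eq:apriori}
\|S^{-12m}\eta(p)\|\le e^{C(m^2+m|p|)}\qquad\text{for }p\in\C^4.
\end{equation}
Moreover, $\|P_s\eta(p)\|$ is negligible, uniformly for $m_{l+4}\le s\le m_{l+7}$ and $p\in\Sigma$ with $\omega\le m$.
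\end{lemma}

\begin{proof}
\emph{Step 1: The a priori bound.} As $T(p)$ shifts $s$ by at most $2$, we have $\|S^{-b-2}(T(p)-w)S^b\|\le C3^b(\omega^2+|w|)$ on $\Sigma$. Hence $\|S^{-12m}\Phi(T(p))\|\le e^{Cm^2}\omega^{12m}$. The Cauchy data of $S^{-12m}\eta$ thus have norm at most $e^{Cm^2}$ in the Sobolev space $H^{-12m-1}$, and they are supported in $|\bx|\le m$. Pairing them with $\chi_0(\bx/m)e^{-i\bp\cdot\bx}$, for a fixed cutoff $\chi_0$ of Gevrey order $2$, gives \eqref{eq:apriori}.

\emph{Step 2: Vanishing to high order.} Put $j=j_0+N$ and let $(p',z)\in\cZ$. We claim that
\begin{equation}\label{eq:vanish}
\big(Y(p')^j\eta(p)\big)(z)=O(|p-p'|^N)\qquad\text{as }p\to p'\text{ in }Q.
\end{equation}
Expand $Y(p')^j=\sum_b\binom jbY(p'-p)^bY(p)^{j-b}$. The terms with $b>N$ have the required order. For $b\le N$, an operator of order $2N$ is applied to $Y(p)^{j_0}\eta(p)$, which is divisible by $\rho^{3N}$ on $Q$ by \eqref{eq:L} and analytic continuation. The result is divisible by $\rho(p,z)^N=\rho(p-p',z)^N$.

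\emph{Step 3: A constant coefficient operator.} Let $V_k$, $k\in\Z$, be the subspace of $V$ on which $v(e^{i\alpha}z)=e^{2ik\alpha}v(z)$. The space $P_sV_k$ is zero for $s<|k|$, and otherwise an irreducible $\SU_2$-module of dimension $2s+1$. The conditions \eqref{eq:L} are preserved by the projections onto $V_k$ and onto the two components of $\C^2$. So we may assume that $\eta$ takes values in one $V_k$ with $|k|\le s$. The chart $z=(x,1)$, $x=x_1+ix_2$, identifies $V_k$ with $L^2(\R^2)$, up to a fixed factor in the norm.

For $y\in\C$ define $p^{(y)}\in Q$ by
\[ \tilde p^{(y)}=i\begin{pmatrix}0&1\\1&-2y\end{pmatrix},\qquad\text{so that}\quad\rho(p^{(y)},(x,1))=2i(x_1-y). \]
Consider the differential operator on $V_k$ given by
\[ (\cC v)(x):=\big(Y(p^{(y)})^jv\big)(x,1)\big|_{y=x_1}. \]
By covariance of $Y$ under the upper unipotent matrices, $\cC$ commutes with translations. So $\cC=q(-i\partial)$ for a polynomial $q$ on $\R^2$. Covariance under $\operatorname{diag}(t,t^{-1})$, $t>0$, shows that $q$ is homogeneous of degree $j$. Finally $q\ne0$: by \eqref{eq:sl2} and $\delta\notin\R$, the function $Y^j(\rho^jv)$ is a non-zero multiple of $v$ where $\rho=0$.

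Let $\kappa\in\R^2$ point in a direction where $|q|$ is maximal on the unit circle, with $j^2\le|\kappa|\le Cs$. Bernstein's inequality for trigonometric polynomials and $\log(1+t)\le\sqrt t$ give
\begin{equation}\label{eq:q}
\Big|\frac{q(\kappa+r)}{q(\kappa)}\Big|\le e^{\sqrt{|r|}},\qquad\Big|\frac{q(\kappa+r)}{q(\kappa)}-1\Big|\le\frac{2j|r|}{|\kappa|}e^{\sqrt{|r|}}\qquad(r\in\R^2).
\end{equation}
Fix a non-zero real radial function $\chi$ of Gevrey order $3/2$, supported in the unit disc. Then $|\widehat{x_1^n\chi}(r)|\le C2^ne^{-2\sqrt{|r|}}$ for all $n\geq0$. Put
\[ \phi_\kappa=e^{i\kappa\cdot x}\chi,\qquad\psi_{\kappa,n}=\cC^*(x_1^n\phi_\kappa)\big/\,\overline{q(\kappa)}. \]
From \eqref{eq:q} and Plancherel's theorem we obtain
\begin{equation}\label{eq:psi}
\|\psi_{\kappa,0}-\phi_\kappa\|\le C_0j/|\kappa|,\qquad\|S^{12m}\psi_{\kappa,n}\|\le2^ne^{Cm^2}.
\end{equation}
For the second bound, note that the derivatives of $\psi_{\kappa,n}$ of order at most $12m$ have norm at most $2^n(Cs)^{12m}$ and support in the unit disc. In the chart, the Laplacian of $\bS^3$ acts on $V_k$ with polynomial coefficients of bounded degree and of size $O(1+k^2)$.

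\emph{Step 4: The pairing with $\psi_{\kappa,0}$ is negligible.} Fix $p\in\Sigma$ with $\omega\le m$. Write $\eps\tilde p=e^A$ with $A$ hermitian, and $\eps(\tilde p^{(0)})^{-1}=e^{A'}$ with $A'\in\mathfrak{su}_2$ depending only on $\eps$. The formula
\[ \tilde\gamma(t,y)=e^{tA}e^{tA'}\tilde p^{((1-t)y)} \]
defines an entire map $\gamma:\C^2\to Q$ with $\gamma(0,y)=p^{(y)}$ and $\gamma(1,y)=p$. It is bounded by $Cm^2$ for $|t|\le2$ and $|y|\le4$. Let
\[ \sum_{n\ge0}y^nG_n:=\frac1{2\pi i}\oint_{|t|=2}\frac{\eta(\gamma(t,y))}{t^N(t-1)}\,dt, \]
a series converging in $C^\infty(\bS^3)$. By \eqref{eq:apriori}, $\|S^{-12m}G_n\|\le4^{-n}2^{-N}e^{Cm^3}$. By \eqref{eq:vanish}, the function $t\mapsto(\cC\eta(\gamma(t,y)))(x)$ vanishes to order $N$ at $t=0$ when $y=x_1$. Cauchy's formula therefore gives $\cC\eta(p)=\sum_nx_1^n\,\cC G_n$. With \eqref{eq:psi},
\[ |\la\psi_{\kappa,0},\eta(p)\ra|=\Big|\sum_n\la\psi_{\kappa,n},G_n\ra\Big|\le2^{-N}e^{Cm^3}. \]
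Our hypotheses are rotation invariant, so the same bound holds with $\pi(g)\eta(p)$, $g\in\SU_2$, in place of $\eta(p)$. Schur orthogonality now yields
\begin{equation}\label{eq:schur}
\|P_s\psi_{\kappa,0}\|\,\|P_s\eta(p)\|\le\sqrt{2s+1}\;2^{-N}e^{Cm^3}.
\end{equation}

\emph{Step 5: The choice of $\kappa$.} Let $(b_i)$ be an orthonormal basis of $P_sV_k$. Then $\sum|b_i|^2=2s+1$ on $\bS^3$. Also $\|\nabla_xb_i\|\le Cs$, because the translations of the chart belong to $\pi(\SL_2(\C))$. Plancherel's theorem gives
\[ \int_{\R^2}\|P_s\phi_\kappa\|^2\,d\kappa=c(2s+1),\qquad\int_{\R^2}|\kappa|^2\|P_s\phi_\kappa\|^2\,d\kappa\le Cs^3. \]
So a disc $|\kappa|\le Cs$ contributes at least $cs$ to the first integral. The integrand is bounded, and it is radial because the rotations of the chart come from $\SU_2$.

If $\|P_s\phi_\kappa\|\le2C_0j/|\kappa|$ held for all $j^2\le|\kappa|\le Cs$, the disc would contribute at most $C(j^4+j^2\log s)$. This is impossible for large $l$, since $s\ge j_0^5$ and $j\le2j_0$. So the inequality fails for some $\kappa$ in this range, which we may take in the direction fixed in Step~3. By \eqref{eq:psi}, $\|P_s\psi_{\kappa,0}\|\ge C_0j/|\kappa|\ge c/s$, and \eqref{eq:schur} finishes the proof.
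\end{proof}

\begin{lemma}\label{lem:rank}
For large $l$ there is a subspace $\cY_l\subset\cK$ of dimension at most $m_{l+5}$ such that
\begin{equation}\label{eq:rank}
\|R_l^+\xi\|+\dist(R_l\xi,\cY_l)\le e^{-m_l^4}\|\xi\|\qquad\text{for all }\xi\in\cL_l.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi,\eta$ be as in Lemma~\ref{lem:key}, and put $\eta^\flat=P_{<m_{l+4}}\eta$. For $\omega\le m$ and $s>m_{l+7}$, the bounds \eqref{eq:off} and \eqref{eq:apriori} give
\[ \|E_{\le m_{l+6}}(p)P_s\eta(p)\|\le e^{-cs/m}(s+1)^{12m}e^{Cm^2}. \]
The sum of these terms is negligible. Together with Lemma~\ref{lem:key}, this shows that $R_l(\eta-\eta^\flat)$ is negligible.

By \eqref{eq:apriori}, $\eta^\flat$ is bounded by $e^{Cm^2}$ on the complex ball $|p|\le4m$. Hence $R_l^+\eta^\flat$ is negligible by \eqref{eq:off}. On $|p|\le2m$, the difference between $\eta^\flat$ and its Taylor polynomial of degree less than $N$ is negligible too. These polynomials lie in a fixed space of dimension at most $CN^4m_{l+4}^3\le m_{l+5}$. Let $\cY_l$ be its image under $\Phi(T)^{-1}R_l$. Since $\Phi(T)^{-1}$ is a contraction commuting with $R_l$ and $R_l^+$, the left side of \eqref{eq:rank} is negligible.
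\end{proof}

\begin{proposition}\label{prop:trace}
There is a sequence $\bn$ such that, for every bounded $\cO$,
\[ \|e^{-\beta\omega}P_{\sH_\bn(\cO)}\|_1\le C_\cO\,\beta^{-5^6}\qquad(0<\beta\le1). \]
\end{proposition}

\begin{proof}
For each large $l$ there is a number $\nu_l$ with the following property: if $n_k\ge\nu_l$ for all $k\ge l$, then \eqref{eq:rank} holds on $\sH_\bn(K_{m_l/2})$ with $2e^{-m_l^4}$ in place of $e^{-m_l^4}$. Otherwise we would find unit vectors $\xi_\nu$ as in Lemma~\ref{lem:limit} violating this bound, and their weak limit would violate Lemma~\ref{lem:rank}. Choose $\bn$ increasing, with $n_l\ge\nu_l$ for large $l$.

Let $\xi\in\sH_\bn(\cO)$ be a unit vector, and let $l$ be large, with $\cO\subset K_{m_l/2}$. Since $0\le1_{[1,m_l]}(\omega)-R_l\le\sum_{k>l}R_k^+$, the vector $1_{[1,m_l]}(\omega)\xi$ lies within $4e^{-m_l^4}$ of $\cY_l$. So $e^{-\beta\omega}\xi$ lies within $5e^{-\beta m_l}$ of $e^{-\beta\omega}\cY_l$, a space of real dimension at most $2m_{l+5}$. For $2m_{l+5}<n\le2m_{l+6}$, the $n$-th singular value of $e^{-\beta\omega}P_{\sH_\bn(\cO)}$ is therefore at most $5\exp(-\beta(n/2)^{5^{-6}})$. Summing over $n$ gives the claim.
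\end{proof}

\subsection{Split nets without modular covariance}\label{sub:main}

\subsubsection{On Minkowski spacetime $\R^{1+3}$}

We fix $\bn$ as in Proposition~\ref{prop:trace} and write $\sH=\sH_\bn$.

\begin{theorem}\label{thm:main}
The net $\cA(\cO)=\cR(\sH(\cO))$ on $\R^{1+3}$ is Poincar\'e covariant, with positive energy, a unique vacuum and a mass gap. It satisfies locality, additivity, the Reeh--Schlieder property, Haag duality, the time slice property, energy nuclearity and the split property.

It is not modular covariant. More precisely, {\rm(MC)} fails for $W_a=W_1$ and some wedge $W_b$ obtained from $W_1$ by a rotation of the $(x_1,x_2)$-plane.
\end{theorem}

In particular, the BW property fails for every Poincar\'e representation under which $\cA$ is covariant.

\begin{proof}
The spectral statements hold because $U$ has mass $1$. Lemma~\ref{lem:net} and Proposition~\ref{prop:dual} give (L), (A), (RS), (HD) and (TS). Lemma~\ref{lem:fock}, with $X=e^{-\beta\omega}$ and $\theta=e^{-\beta}$, and Proposition~\ref{prop:trace} give (N) for $\beta\le1$. For $\beta\ge1$ the nuclear norm is then at most $1+Ce^{-\beta}$ by the mass gap. So (N) holds, and (S) follows.

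Suppose that (MC) holds for all the pairs in the statement. We show first that this forces the BW property for $U$, and then that the BW property is false. Write $\Delta=\Delta_{\sH(W_1)}$ and
\[ Z(t)=U(\lambda_{W_1}(2\pi t))\Delta^{it}. \]
By Borchers' Theorem and covariance, $Z$ is a one-parameter group commuting with the translations and with the rotations about the $x_1$-axis \cite[Prop.~3.1]{Mo18}. By assumption it fixes each $\sH(W_b)$. It therefore fixes $\sH(W)$ for every wedge $W$ obtained from $W_1$ by rotations and translations. Each set $(K_r+x)'$ is a union of such wedges. By (A) and (HD), $Z(t)$ fixes all $\sH(K_r+x)$, and hence all $\sH(\cO)$.

We now follow the idea of \cite[\S 3]{BGL93}. Let $\cG$ be the group of unitaries of $\cH$ which commute with the translations and fix all $\sH(\cO)$. For bounded $\cO\ne\emptyset$, it commutes with the compression of $e^{-\omega}$ to $\sH(\cO)$, which is compact and injective. By (RS), the finite-dimensional $\cG$-invariant subspaces span $\cH$. So $\cG''$ is a direct sum of matrix algebras. The Lorentz group normalizes $\cG$. Being connected, it preserves each summand, and it acts trivially there because it has no non-trivial continuous homomorphism into a compact Lie group. Hence $Z(t)$ commutes with $U$.

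The cyclic subspace $\sH(W_1')\subset\sH(W_1)'$ is invariant under $\Delta^{it}$, so it equals $\sH(W_1)'$ and has modular operator $\Delta^{-1}$. Conjugating with a rotation which maps $W_1$ to $W_1'$ gives $Z(t)=Z(-t)$. Thus $Z(t)=1$, which is the BW property.

Let $\varphi\ne0$ be a scalar test function of Gevrey order $2$ supported in $W_1$. Let $\xi\in\sH(W_1)$ have first component $F_0(T)(\hat\varphi\otimes1)$, where $1\in V$ is constant on $\bS^3$, and second component $0$. For $p_0>0$ the unit vector $\rho(p,\cdot)^{-1+i}$ spans $E_0(p)V$. Pairing the first component with it is a bounded intertwiner from $\cH$ to the scalar representation on the upper sheet of $\Sigma$. Writing $p_0=\cosh r$, we find that it maps $\xi$ to
\begin{equation}\label{eq:sph}
F_0(\tfrac14)\,\hat\varphi(p)\cdot\frac12\int_{-1}^1(\cosh r+t\sinh r)^{-1-i}\,dt=F_0(\tfrac14)\,\hat\varphi(p)\,\frac{\sin r}{\sinh r}.
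\end{equation}
Write $(p_0,p_1)=\mu(\cosh\theta,\sinh\theta)$ with $\mu^2=1+p_2^2+p_3^2$, so that the boosts of $W_1$ translate $\theta$. Since $\xi\in\operatorname{dom}\Delta^{1/2}$, the BW property implies that, for almost all $(p_2,p_3)$, the function \eqref{eq:sph} extends holomorphically in $\theta$ to one of the strips $0<\pm\Im\theta<\pi$. The factor $\hat\varphi$ is entire in $\theta$, and not identically zero for almost all $(p_2,p_3)$. So $\sin r/\sinh r$ extends meromorphically to this strip for some $\mu>1$.

As a function of $p_0$, however, $\sin r/\sinh r$ is holomorphic off $(-\infty,-1]$ and is asymptotic to a non-zero multiple of $(p_0+1)^{-1/2}$ at $-1$. Along $\theta=\pm i\vartheta$, the value $p_0=\mu\cos\vartheta$ reaches $-1$ at some $\vartheta<\pi$, with non-zero derivative. A meromorphic function cannot have this behaviour, and we have reached a contradiction.
\end{proof}

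\subsubsection{On de Sitter spacetime and on $\R^{1+2}$}

We regard $\dS^3=\{x^2=-1\}$, $\R^{1+2}=\{x_3=0\}$ and their intersection $\dS^2$ as submanifolds $M\subset\R^{1+3}$. The wedges of $M$ are the transforms of $W_1\cap M$ under its connected isometry group.

\begin{corollary}\label{cor:ds}
On each of $\dS^2$, $\dS^3$ and $\R^{1+2}$ there is a local covariant net which has the Reeh--Schlieder property for all open sets and the split property for double cones, and is not modular covariant. On $\R^{1+2}$ it has positive energy.
\end{corollary}

\begin{proof}
For open $\cO\subset M$, let $\sH_M(\cO)$ be the closed span of the $\sH(K)$, where $K$ runs over the double cones of $\R^{1+3}$ with both tips in $M$ and $K\cap M\subset\cO$. Spacelike separation and strict inclusion of double cones are determined by their tips. So covariance, locality, cyclicity and the split property pass to the new net.

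Every compact subset of $W_1$ lies in the double cone with tips $(\pm\sinh t,\cosh t,0,0)\in M$ for large $t$, and every double cone with tips in $W_1$ lies in $W_1$. Hence $\sH_M(W_1\cap M)=\sH(W_1)$. The rotations of the $(x_1,x_2)$-plane and the boosts of $W_1$ preserve $M$, so Theorem~\ref{thm:main} shows that (MC) fails.
\end{proof}

\section{Outlook: Higher dimensions, particle content and wedge duality}\label{sec:4}

\noindent{\bf Local examples in every dimension.} The construction above is specific to four dimensions, and we have not obtained the full list of properties in any other dimension. If duality and nuclearity are dropped, a much simpler construction works on $\R^{1+d}$ and $\dS^d$ for all $d\ge2$. It is a direct integral, over all rest frames, of nets of the type introduced by Yngvason \cite{Yn94}.

\begin{proposition}
For every $d\ge2$ there is a one-particle net on $\R^{1+d}$ which satisfies {\rm(L), (A)} and {\rm(RS)} but not {\rm(MC)}. There is also a Lorentz covariant net on $\dS^d$ which satisfies {\rm(L)} and {\rm(RS)} but not {\rm(MC)}.
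\end{proposition}

\begin{proof}
Define $\Sigma,Q,\cK,\cH$ as before in dimension $1+d$, with $V\otimes\C^2$ replaced by $L^2(\Sigma_+)$, where $\Sigma_+\ni q$ is the upper sheet. Let $\sN(\cO)$ be the closed span of the functions $\hat f(p,q)$ with $f\in C_c^\infty(\cO\times\Sigma_+)$, and let $\sH(\cO)\subset\sN(\cO)$ be that of the functions $(qp)\hat f(p,q)$. Both nets are covariant, local and additive. Since $|qp|\ge1$, the space $\sH(\R^{1+d})$ is all of $\cK$, and (RS) follows as before.

Suppose that $\sH$ satisfies (MC). Then $\sH(W)=\sH(W')'$, as in the proof of Theorem~\ref{thm:main}. Thus $\sN(W)\subset\sN(W')'\subset\sH(W)$, and the bounded operator $(qp)^{-1}$ preserves every $\sN(W)$. For $f$ as above and almost every $q$, the function $\hat f/(qp)$ then has compactly supported Cauchy data, so it extends holomorphically to $Q$. This fails if $\hat f(p,q)\ne0$ at some point of $Q\times\Sigma_+$ with $qp=0$, and such $f$ exist. So $\sH(W)\ne\sH(W')'$ for all $W$, by covariance, and (MC) fails. The net on $\dS^d$ defined as in Corollary~\ref{cor:ds} has the same wedge subspaces, so it violates (MC) as well.
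\end{proof}

\noindent{\bf Particle content.} The one-particle space in Theorem~\ref{thm:main} contains each integer spin $s$ with multiplicity $4(2s+1)$, always with mass $1$. Energy nuclearity and Haag duality therefore do not force a finite degeneracy of the mass shell, which is assumed in Mund's theorem \cite{Mu01}. The sequence $\bn$ was found by a compactness argument and is not explicit. Our exponent $\gamma$ in (N) is very large, and we do not know whether there is a counterexample with the free field value $\gamma=3$.

\medskip
\noindent{\bf Wedge duality.} Theorem~\ref{thm:main} gives Haag duality for double cones. We have not decided whether this net also satisfies $\cA(W)'=\cA(W')$ for wedges. The proof of Proposition~\ref{prop:dual} averages over small Lorentz transformations, which move a double cone only slightly but move distant parts of a wedge arbitrarily far.

\end{document}
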